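\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,cite}
\renewcommand{\thesection}{\Roman{section}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sch}{Schr\"o\-ding\-er}
\newcommand{\QED}{\quad Q.E.D.\par\medskip}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1.}\ }
\newcommand{\pf}[1]{\par\smallskip\noindent{\em #1.}\ }

\begin{document}
\title{On the Darboux transformation and the inverse scattering problem for the time-dependent \sch{} equation}
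\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study to what extent a real potential $V(x,t)$ in one space dimension is determined by the scattering operator $S$ of the time-dependent \sch{} equation (TDSE), with no smallness assumption. We prove that a potential in the scale-invariant class $L^{3/2}(\RR^2)$ has $S=1$ if and only if it is a multi-lump of the KP-I equation, that is, one of an explicit family of rational Darboux transforms of the free particle. For an open and dense set of potentials in $L^{6/5}\cap L^2$, every other potential of this class with the same $S$ is a binary Darboux transform of the given one, and $S$ together with finitely many discrete data determines the potential. For rapidly decreasing potentials the discrete data are themselves determined by $S$. Two exponentially decaying real potentials with the same scattering operator always coincide.
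\end{abstract}

\noindent PACS numbers:\enspace 03.65.Nk, 03.65.Ge, 02.30.Zz, 02.30.Ik

\section{Introduction}

The Darboux transformation is one of the few general tools for solving the time-dependent \sch{} equation (TDSE) in $1+1$ dimensions, \cite{MS91,BS96}. Finkel, Gonz\'alez-L\'opez, Kamran and Rodr\'\i guez showed in \cite{FGKR} that a first-order Darboux transformation between real potentials is always a stationary one in disguise; see also \cite{CIJN}. They concluded that it has little to add to the time-independent theory. Their theorem does not cover the binary Darboux transformation of \cite{MS91}, which preserves reality automatically. One would thus like to know which real potentials the Darboux method really connects, in terms that make no reference to the method itself.

For the stationary equation the answer comes from scattering theory. The reflectionless potentials are the multi-solitons of Kay and Moses, \cite{KM56}. More generally, the reflection coefficient fixes a short-range potential up to the addition and removal of bound states by Darboux transformations, \cite{DT79}.

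The corresponding problem for the TDSE underlies the integration of the KP-I equation. It was treated formally by Manakov, \cite{Ma81}, and by Fokas and Ablowitz, \cite{FA83}. The rigorous direct theory of Zhou, \cite{Zh90}, and its later developments, \cite{FS99,DLP}, use a smallness condition which excludes poles of the Jost solutions. Large potentials do produce poles. The rational lumps of \cite{MZBIM} have simple poles, and families with poles of higher order were found in \cite{VA99,ACTV} and organized by partitions in \cite{CZ22}. Localized travelling waves of KP-I are classified in \cite{LWY}, and Darboux transformations on a decaying background are studied in \cite{BPPP99}. To our knowledge, it has not been proved that the lumps exhaust the potentials with trivial scattering, nor that a large potential is determined by its scattering operator, even if it is smooth and compactly supported. Uniqueness theorems are available in two or more space dimensions, \cite{CR23,Ji26}, where the data depend on more variables than the potential. In one dimension both depend on two variables.

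The main purpose of this paper is to show that, for generic potentials of any size, the binary Darboux transformation is the only ambiguity in this inverse problem. We first classify all real potentials in $L^{3/2}(\RR^2)$ with trivial scattering operator (Theorem~1). We then prove that two potentials with the same scattering operator $S$ are related by a binary Darboux transformation, provided that $S$ satisfies an open and dense regularity condition (Theorem~2). Poles of any order are allowed. Finally, we show that the ambiguity disappears under rapid decay, and that for exponential decay no condition on $S$ is needed (Theorem~3). This differs from the stationary case, in which the bound state data remain free for such potentials.

Several of our tools come from earlier work. The Green function is that of \cite{Ma81,FA83}, and its uniform bound is a Carleman inequality of the type proved in \cite{KS88}. Differentiating it in the spectral parameter is a device of the resolvent approach, \cite{BPPP03}. Our discrete data are modelled on Wilson's adelic Grassmannian, \cite{Wi93}, and our notion of a generic potential on that of Beals and Coifman, \cite{BC84}.

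In Section~\ref{sec.gen} we review the scattering operator and the Darboux transformation, and construct the Jost solutions of an arbitrary potential in $L^{3/2}$. Section~\ref{sec.tr} contains the classification of transparent potentials. In Section~\ref{sec.iso} we compare two potentials with the same scattering operator. Section~\ref{sec.con} lists some questions that remain open.

\section{General background}\label{sec.gen}

We write $z=(x,t)$, $p=-i\pa_x$, $D=i\pa_t+\pa_x^2$ and $e_k(z)=e^{ikx-ik^2t}$, so that the TDSE reads $D\psi=V\psi$. All potentials are real. We set $L^r=L^r(\RR^2)$, $\cH=L^2(\RR)$ and $X=L^6\cap C_b(\RR,\cH)$. Inner products are antilinear in their first argument.

Let $U(t)=e^{-itp^2}$, and define
$$
(Ef)(t)=U(t)f\,,\qquad (G_rF)(t)=-i\int_{-\infty}^tU(t-s)F(s)\,ds\,.
$$
By the Strichartz inequalities, $E:\cH\to X$ and $G_r:L^{6/5}\to X$ are bounded. Multiplication by $V\in L^{3/2}$ maps $L^6$ into $L^{6/5}$. We shall use the following standard facts, obtained as in \cite{Ya87} by cutting the time axis into finitely many intervals on which $V$ is small. The operator $1-G_rV$ is invertible on $L^6$. If $\Omega=(1-G_rV)^{-1}E$, then $u=\Omega f$ is the only solution of the TDSE in $X$ with $U(-t)u(t)\to f$ as $t\to-\infty$. The maps $\Omega(t):f\mapsto u(t)$ are unitary. As $t\to+\infty$ we have $U(-t)u(t)\to Sf$, where
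\begin{equation}\label{S}
S=1-iE^*V\Omega
\end{equation}
is the unitary {\em scattering operator}. We call $V$ {\em transparent} if $S=1$. Note that the $L^{3/2}$ norm is invariant under the scaling $V\mapsto c^2V(cx,c^2t)$.

Let $\vp=(\vp_1,\dots,\vp_n)$ be a row of solutions of the TDSE with potential $V_1$, and let $M(x,t)$ be an invertible Hermitian matrix with
\begin{equation}\label{Mxt}
M_x=-\vp^\dagger\vp\,,\qquad iM_t=\vp^\dagger\vp_x-\vp_x^\dagger\vp\,.
\end{equation}
The {\em binary Darboux transformation}, \cite{MS91}, is given by
\begin{equation}\label{BDT}
T=1+\vp M^{-1}\pa_x^{-1}\vp^\dagger\,,\qquad V_2=V_1-2\pa_x^2\log|\det M|\,.
\end{equation}
It maps solutions for $V_1$ to solutions for $V_2$. Here the primitive $\pa_x^{-1}\vp^\dagger u$ is taken with respect to both variables, as in \eqref{Mxt}.

\head{Example} Let $\vp_1,\dots,\vp_n$ be linearly independent solutions of the free equation, each of which is a polynomial in $z$ times $e_{\ka_j}$, with $\im\ka_j>0$. Set
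\begin{equation}\label{lump}
V=-2\pa_x^2\log\det M\,,\qquad M=\int_x^\infty\vp^\dagger\vp\,dy\,.
\end{equation}
The $\vp_j$ are independent at each fixed time, so $M>0$ and $V$ is smooth. These are the {\em multi-lump} potentials (cf.\ \cite{ACTV,CZ22}); the case $n=0$ is $V=0$. Let us verify that they belong to $L^{3/2}$ and are transparent.

If $\vp_j(x,0)=e^{i\ka_jx}P_j(x)$, then
$$
\vp_j(x+s,t)=e_{\ka_j}(z)\,e^{i\ka_js}\big(e^{(x-2\ka_jt)\pa_s+it\pa_s^2}P_j\big)(s)\,.
$$
We may assume that the $P_j$ attached to a given $\ka$ have distinct degrees $m_1<\dots<m_\nu$. Put $d_\ka=\sum_i(m_i-i+1)$. On the exterior product of these polynomials, $\pa_s$ and $\pa_s^2$ induce derivations $\delta_1$ and $\delta_2$, which lower the total degree by one and by two. Hence $\delta_1^a\delta_2^b$ annihilates the product if $a+2b>d_\ka$. On the other hand, $\delta_1^{d_\ka}$ maps it to a non-zero multiple of $1\wedge s\wedge\dots\wedge s^{\nu-1}$, since $\delta_1$ has non-negative matrix elements in the basis of ordered monomials. Thus, in $\bigwedge^nL^2(0,\infty)$,
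\begin{equation}\label{wedge}
\bigwedge_j\vp_j(x+\cdot\,,t)=\prod_je_{\ka_j}(z)\Big[\omega\prod_\ka(x-2\ka t)^{d_\ka}+\dots\Big]\,,
\end{equation}
where $\omega\ne0$ and the dots stand for a polynomial of lower degree in $z$. The squared norm of \eqref{wedge} is $\det M$. It follows that $V=-2\pa_x^2\log\tau$, where $\tau$ is a positive polynomial with leading part $\|\omega\|^2\prod|x-2\ka t|^{2d_\ka}$. Therefore
\begin{equation}\label{tail}
V=4\re\sum_\ka\frac{d_\ka}{(x-2\ka t)^2}+O(|z|^{-3})\,,
\end{equation}
and $V=0$ if all the $d_\ka$ vanish.

For real $k$, the transform of $e_k$ is the solution
\begin{equation}\label{psit}
\tilde\psi(z,k)=e_k-\vp M^{-1}\int_x^\infty\vp^\dagger e_k\,dy\,.
\end{equation}
Note that $1-\tilde\psi/e_k=\int_0^\infty K_z(0,s)e^{iks}ds$, where $K_z$ is the kernel of the orthogonal projection of $L^2(0,\infty)$ onto the span of the $\vp_j(x+\cdot\,,t)$. This span lies in a fixed finite-dimensional space of exponential polynomials, and by \eqref{wedge} it has a limit as $|z|\to\infty$. Hence $\tilde\psi/e_k$ is a finite sum $\sum c_a(z)r_a(k)$, where the $r_a$ are rational and bounded on $\RR$, and the $c_a$ have limits at infinity. The function $b=\sum c_a(\infty)r_a$ tends to $1$ as $k\to\infty$. For $\hat f\in C_c^\infty$, the solution $u=\sum c_a\,Er_a(p)f$ lies in $X$, and $U(-t)u(t)\to b(p)f$ both as $t\to-\infty$ and as $t\to+\infty$. Since $b(p)$ has dense range, $S=1$.

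\medskip
We turn next to the Jost solutions of a general potential. The spectral parameter $k$ ranges over the disjoint union $\Pi$ of the two closed half-planes, whose boundary points are written $k\pm i0$. For $\im k\ge0$, let $G_k$ be the convolution with
\begin{equation}\label{gk}
g_k(x,t)=-\frac{i\operatorname{sgn}t}{2\pi}\int_{t\xi<0}e^{i\xi x-it(\xi^2+2k\xi)}\,d\xi\,,
\end{equation}
and in the lower half-plane set $G_k=G_{\bar k}^*$. Then $G_k$ is a right inverse of $e_k^{-1}De_k=D+2ik\pa_x$. Cauchy's theorem in the variable $l=k+\xi$ gives
\begin{equation}\label{entire}
e_kg_k=g_{\pm i0}\mp\frac i{2\pi}\int_0^ke_l\,dl\,,\qquad \pm\im k\ge0\,,\quad t\ne0\,.
\end{equation}
For $V\in L^{3/2}$ we write $V=vw$, with $v=|V|^{1/2}$ and $w=v\operatorname{sgn}V$ in $L^3$.

\head{Lemma 1}
(a) The operators $G_k:L^{6/5}\to X$ are uniformly bounded, and $G_k:L^{3/2}\to L^6$ has norm at most $C|\im k|^{-1/2}$. Both are holomorphic off the real axis.

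(b) If $F\in L^{6/5}$, then $(G_kF)(t)\in\cH$ is continuous in $k\in\Pi$, and $G_kF\to0$ in $X$ as $|k|\to\infty$. For non-real $k$, $(G_kF)(t)\to0$ as $t\to\infty$.

(c) If $a,b\in L^3$, then $aG_kb$ is compact on $L^2$ and norm continuous in $k\in\Pi$.

(d) If $V\in L^{3/2}$, then $1-G_kV$ has a uniformly bounded inverse on $L^6$ for all large $|k|$.

\pf{Proof} The modulus of the integrand in \eqref{gk} is monotone and at most one. Van der Corput's lemma thus gives $|g_k|\le C|t|^{-1/2}$. Convolution with $g_k(\cdot\,,t)$ is a contraction on $\cH$, so by interpolation it maps $L^{6/5}(\RR)$ to $L^6(\RR)$ with norm at most $C|t|^{-1/3}$. The Hardy--Littlewood--Sobolev inequality in $t$ yields the bound $L^{6/5}\to L^6$. It does so separately for the retarded ($t>0$) and the advanced ($t<0$) parts of $g_k$. The squared norm of $(G_kF)(t)$ is a sum of two double integrals over time, whose kernels obey the same bounds; this gives the estimate in $X$. Next, $\|g_k(\cdot\,,t)\|_\cH=(8\pi|t\im k|)^{-1/2}$. Young's inequality in $x$ and the Hardy--Littlewood--Sobolev inequality in $t$ then give the bound $L^{3/2}\to L^6$. Holomorphy follows from these bounds and \eqref{entire}.

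It suffices to check (b) on dense sets. For the continuity, take $F\in C_c^\infty$ and use dominated convergence. For the two limits, take $\hat F(\xi,\omega)\in C_c^\infty(\{\xi\ne0\})$. If $k$ is large or non-real, then $G_kF$ has Fourier transform $-\hat F/(\omega+\xi^2+2k\xi)$, and both claims are clear.

In (c) we may assume that $a$ and $b$ are bounded and compactly supported. The claim then holds because $g_k$ is a continuous function of $k$ with values in $L^1_{\rm loc}$.

For (d), observe that $1-G_kV$ and $1-vG_kw$ are invertible together, with
\begin{equation}\label{BS}
(1-G_kV)^{-1}=1+G_kw(1-vG_kw)^{-1}v\,.
\end{equation}
Let $k$ lie in the closed first quadrant. Rotating the contour in \eqref{gk} by $\pi/4$, we obtain for $t<0$
$$
|g_k(x,t)|\le\int_0^\infty e^{\rho|x|-\sqrt2|tk|\rho-|t|\rho^2}d\rho\longrightarrow0\qquad(|k|\to\infty)\,.
$$
As in (c), the advanced part of $vG_kw$ therefore tends to zero in norm. Now cut the time axis into finitely many intervals on which $V$ is small in $L^{3/2}$. The retarded part of $vG_kw$ becomes block triangular, with diagonal blocks of norm at most $1/2$. Hence $1$ minus this part has a uniformly bounded inverse, which proves (d) in the first quadrant. In the second quadrant the two parts exchange roles, since $g_{-\bar k}(x,t)=\overline{g_k(x,-t)}$. For the lower half-plane we take adjoints.\QED

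Let $Z\subset\Pi$ be the set of points at which $1-G_kV$ is not invertible. It is compact and symmetric under conjugation. By the analytic Fredholm theorem, its non-real points are isolated, and are poles of the inverse. We define the {\em Jost solution} by
\begin{equation}\label{jost}
\psi(k)=e_k\,\mu(k)\,,\qquad\mu=1+m\,,\qquad m(k)=(1-G_kV)^{-1}G_k(V)\,,
\end{equation}
where $G_k(V)$ denotes $G_k$ applied to the function $V$. The function $m$ is meromorphic in $\CC\setminus\RR$ with values in $L^6$, and
\begin{equation}\label{mbound}
\|m(k)\|_6\le C|\im k|^{-1/2}\qquad\text{for large }|k|\,.
\end{equation}
The Jost solution and all its Laurent coefficients solve the TDSE.

\head{Lemma 2} Let $\cG(k)=e_k(1-G_kV)^{-1}G_ke_k^{-1}$ and $F,F'\in C_c^\infty(\RR^2)$. For $\pm\im k>0$,
\begin{equation}\label{der}
\frac d{dk}\ip{F'}{\cG(k)F}=\mp\frac i{2\pi}\ip{F'}{\psi(k)}\ip{\psi(\bar k)}F\,.
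\end{equation}
In particular, at every non-real point $\ka$,
\begin{equation}\label{bil}
\Res_{k=\ka}\psi(z,k)\,\overline{\psi(z',\bar k)}=0\,.
\end{equation}

\pf{Proof} For $V=0$, in which case we write $\cG_0$ for $\cG$, eq.~\eqref{der} follows from \eqref{entire}. Suppose that $V$ is bounded and compactly supported. On any compact set containing the supports we have $\cG=(1-\cG_0V)^{-1}\cG_0$ and $\psi=(1-\cG_0V)^{-1}e_k$. Hence $\cG'=(1-\cG_0V)^{-1}\cG_0'(1-V\cG_0)^{-1}$, which is \eqref{der}. By Lemma~1(a), both sides are continuous in $V\in L^{3/2}$, locally uniformly off $Z\cup\RR$. This gives the general case. Finally, the derivative of a meromorphic function has no residues.\QED

For real $k$, let $P_k^\pm$ be the spectral projections of $p$ on the half-lines $\pm(p-k)>0$. By \eqref{gk},
\begin{equation}\label{Gpm}
G^\pm(k):=e_kG_{k\pm i0}\,e_k^{-1}=G_r+iEP_k^\pm E^*\,.
\end{equation}
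Together with \eqref{S}, this gives
\begin{equation}\label{A}
(1-G^\pm(k)V)\,\Omega=EA_k^\pm\,,\qquad A_k^\pm=1+P_k^\pm(S-1)\,.
\end{equation}
Moreover, $(1-G_rV)^{-1}(1-G^\pm V)=1-i\Omega P_k^\pm E^*V$. Exchanging the factors $\Omega$ and $P_k^\pm E^*V$, we see that $k\pm i0\notin Z$ if and only if $A_k^\pm$ is invertible.

We call $S$ {\em regular} if $A_k^+$ is invertible for all real $k$. Equivalently, the compression of $S$ to each half-line of momenta $p>k$ is invertible. In this case $Z$ does not meet the real axis, and is therefore finite.

The proof of Lemma~1(c) shows that $wEE^*w$, and hence $E^*w$, is compact. It follows that $S-1$ and $U(-t)\Omega(t)-1$ are compact. In particular, $A_k^+$ is norm continuous in $k$, with limit $1$ at $+\infty$ and limit $S$ at $-\infty$.

\section{The transparency condition and the Darboux transformation}\label{sec.tr}

We are now ready for the first of our main results.

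\head{Theorem 1} A real potential $V\in L^{3/2}(\RR^2)$ is transparent if and only if it is one of the multi-lump potentials \eqref{lump}.

\pf{Proof} The ``if'' part was proved in the Example above. Suppose that $S=1$. Then $A_k^\pm=1$, so $Z$ is a finite set of non-real points.

We first show that $\mu$ is rational in $k$. By \eqref{Gpm}, \eqref{A} and the resolvent identity,
$$
\cG(k\pm i0)=(1-G_rV)^{-1}G_r+i\,\Omega P_k^\pm E^*(1-VG_r)^{-1}\,.
$$
The sum of these two boundary values is thus an operator $B$ independent of $k$. Restrict all operators to $L^2(K)$, with $K\subset\RR^2$ compact. By Lemma~1(c) and \eqref{BS}, the function equal to $\cG(k)$ in the upper half-plane and to $B-\cG(k)$ in the lower one is continuous across $\RR$. It is therefore meromorphic in $\CC$. By \eqref{der}, its derivative has kernel $-\frac i{2\pi}\psi(z,k)\overline{\psi(z',\bar k)}$ in both half-planes. Removing the entire factors $e_k^{\pm1}$, we conclude that
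$$
r(k)=\ip{F'}{\mu(k)}\ip{\mu(\bar k)}F\,,\qquad F,F'\in C_c^\infty(\RR^2)\,,
$$
is meromorphic in $\CC$, with all its poles in $Z$.

By \eqref{mbound}, $|r|\le C(1+|\im k|^{-1})$ for large $|k|$. If $a$ is real, then $|(k-a)^2-1|=2|\im k|$ on the circle $|k-a|=1$. The maximum principle applied to $((k-a)^2-1)r$ thus shows that $r$ is bounded near infinity. Choose a real polynomial $q$ such that $qm$ has no poles. Then $q^2r$ is a polynomial of degree at most $2\deg q$. Now take $\int F=1$ and translate $F$ to infinity. Since $m(\bar k)\in L^6$, the second factor of $r$ tends to $1$. Hence $q^2\ip{F'}{\mu}$ is also a polynomial of degree at most $2\deg q$. As $F'$ is arbitrary, $\mu$ is rational in $k$, and by \eqref{mbound} it tends to $1$ at infinity.

We next solve for $\mu$. Let $b$ be a product of factors $(k-\ka)/(k-\bar\ka)$, $\im\ka>0$, such that $\tilde\psi=b\psi$ has no poles in the upper half-plane. Since $b(k)\overline{b(\bar k)}=1$, the identity \eqref{bil} also holds for $\tilde\psi$. Write the sum of the principal parts of $\overline{\tilde\psi(z,\bar k)}$ as
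$$
\sum_{j=1}^n\overline{\chi_j(z)}\,r_j(k)\,,
$$
where $r_j$ is a polynomial in $(k-\ka_j)^{-1}$ without constant term and $\im\ka_j>0$. We take the $r_j$ attached to each pole to be linearly independent, and likewise the $\chi_j$. The functions
$$
\vp_j=\Res_{k=\ka_j}r_j(k)\,e_k
$$
are then linearly independent free solutions of the type allowed in \eqref{lump}. The rational function $\tilde\psi/e_k-1$ is the sum of its principal parts. Thus, for $\im k\ge0$,
\begin{equation}\label{pp}
\tilde\psi(k)=e_k+\sum_j\chi_j\Res_{l=\bar\ka_j}\overline{r_j(\bar l)}\,\frac{e_ke_l^{-1}}{k-l}
=e_k-i\sum_j\chi_j\int_x^\infty\bar\vp_j\,e_k\,dy\,.
\end{equation}
By \eqref{bil} and the independence of the $\chi_j$, we have $\Res_{\ka_j}r_j\tilde\psi=0$ for every $j$. Inserting \eqref{pp}, we obtain $\vp=i\chi M$, where $M$ is the Gram matrix in \eqref{lump}. Hence $\tilde\psi$ is given by \eqref{psit}.

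Finally, expand $\tilde\psi/e_k=1+w_1/k+\cdots$ at infinity. From \eqref{psit} we find $w_1=-i\vp M^{-1}\vp^\dagger=i\pa_x\log\det M$. The term of order $k^0$ in the TDSE gives $V=2i\pa_xw_1$, which is \eqref{lump}.\QED

No smoothness was assumed in Theorem~1. Combining it with \eqref{tail}, we obtain the following

\head{Corollary} Every transparent potential in $L^{3/2}$ is a rational function without real singularities, and has the asymptotic form \eqref{tail} with integers $d_\ka\ge0$. The only transparent potential in $L^{3/2}\cap L^1$ is $V=0$.

\pf{Proof} If $V\ne0$, the leading term of \eqref{tail} is homogeneous of degree $-2$ and does not vanish on the line $t=0$. Hence $V$ is not integrable.\QED

\head{Example} The choice $n=1$, $\vp_1=(x-it-1)e_{i/2}$ gives the single lump
$$
V=-2\pa_x^2\log(x^2+t^2+1)\,.
$$
Up to the function of time $-(1+t^2)^{-1}$, this is the potential built in the last example of \cite{FGKR} from the Hermite polynomial $H_2$. It is therefore equivalent to a stationary potential under a point transformation.

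This fails for general multi-lumps. Suppose that $V$ involves exactly two points $\ka_1,\ka_2$, with $d_{\ka_j}>0$, and that they have different real parts and different imaginary parts. A point transformation to a stationary potential $\overline V$ would give
$$
V=C(t)^{-2}\,\overline V\big(x/C(t)+B(t)\big)+\text{(a quadratic polynomial in $x$)}\,,
$$
with $B$ and $C$ real and $C$ of constant sign, \cite{FGKR}. The complex poles of $V(\cdot\,,t)$ would then form the set $C(t)(\Sigma-B(t))$, with $\Sigma$ fixed. These poles, divided by $2t$, converge to $\{\ka_1,\bar\ka_1,\ka_2,\bar\ka_2\}$ as $t\to\pm\infty$. Since $C/t$ has opposite signs in the two limits, this set would be symmetric about a real point, which it is not.

\section{Potentials with the same scattering operator}\label{sec.iso}

In this section we work in the class $\cV$ of real potentials in $L^{6/5}\cap L^2$. It is contained in $L^{3/2}$ and contains the multi-lumps.

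Let $\ka$ be non-real, and let $N\ge1$ bound the order of the poles of $\psi$ at $\ka$ and $\bar\ka$. Denote by $\cJ_\ka$ the span of the powers $(k-\ka)^j$ with $-N\le j<N$. Let $W_\ka\subset\cJ_\ka$ consist of the truncated Laurent series of the functions $\ip F{\psi(k)}$, $F\in C_c^\infty(\RR^2)$. We shall see that $\dim W_\ka=N$. These points of finite-dimensional Grassmannians are the {\em discrete data} of $V$. When comparing two potentials we use the same $N$ for both.

\head{Theorem 2} Let $V_1,V_2\in\cV$ have the same scattering operator $S$, and suppose that $S$ is regular.

(a) There are solutions $\vp_1,\dots,\vp_n$ for $V_1$, which are linear combinations of Laurent coefficients of $\psi_1$ at the points of $Z_1\cup Z_2$, and an invertible Hermitian matrix $M$ with $M_x=-\vp^\dagger\vp$, such that
$$
V_2=V_1-2\pa_x^2\log|\det M|\,,\qquad\Omega_2(t)\Omega_1(t)^*=1+\vp M^{-1}\pa_x^{-1}\vp^\dagger\,.
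$$
In each component, $\pa_x^{-1}$ is either $\int_{-\infty}^x$ or $-\int_x^\infty$.

(b) If the spaces $W_\ka$ of $V_1$ and $V_2$ coincide at the finitely many points $\ka\in Z_1\cup Z_2$ with $\im\ka>0$, then $V_1=V_2$.

\medskip
We call $V$ {\em rapidly decreasing} if $(1+|z|)^aV\in L^2$ for all $a$, and {\em exponentially decaying} if $e^{\epsilon|z|}V\in L^2$ for some $\epsilon>0$.

\head{Theorem 3} Let $V_1$ and $V_2$ be rapidly decreasing real potentials with the same scattering operator $S$. If $S$ is regular, or if both potentials are exponentially decaying, then $V_1=V_2$.

\medskip
The Proposition at the end of this section shows that regularity is an open and dense condition. We begin with two lemmas.

Every $F\in L^{6/5}$ is the product of a function in $L^3$ and a function in $L^2$. By Lemma~1(c), it follows that
$$
(1-VG_k)^{-1}F=F+w(1-vG_kw)^{-1}vG_kF
$$
is continuous on $\Pi\setminus Z$ with values in $L^{6/5}$. For $V\in\cV$ we have $m=G_k(1-VG_k)^{-1}V$. Hence, for each $t$, the function $m(\cdot\,,t,k)\in\cH$ extends continuously to $\Pi\setminus Z$. By Lemma~1(b,d), it tends to zero as $|k|\to\infty$.

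Let $V_1,V_2\in\cV$ have the same $S$, not necessarily regular. Fix $t$ and $f,g\in C_c^\infty(\RR)$, and set
$$
T=\Omega_2(t)\Omega_1(t)^*\,,\qquad\Phi(k)=\ip g{\psi_2(\cdot\,,t,k)}\ip{\psi_1(\cdot\,,t,\bar k)}f\,.
$$
At the real points where $A_k^+$ is invertible, define
$$
Q_k=(A_k^+)^{-1}P_k^+S\,,\qquad\Gamma(k)=\ip{\Omega_2(t)^*g}{Q_k\,\Omega_1(t)^*f}\,.
$$
The essential point is that $Q_k$ depends only on $S$.

\head{Lemma 3} We have $\Gamma'(k)=-\Phi(k+i0)/2\pi$ and $\Gamma(-\infty)-\Gamma(+\infty)=\ip g{Tf}$. If the support of $g$ lies strictly to the right of that of $f$, then the integral of $\Phi$ over the upper semicircle $|k|=R$ tends to zero as $R\to\infty$.

\pf{Proof} We have $A_k^+=P_k^-+P_k^+S$, and the unitarity of $S$ will be used through $(A_k^-)^*=P_k^++S^*P_k^-$. These give $Q_k(A_k^-)^*=P_k^+$, and therefore
\begin{equation}\label{QQ}
A_{k'}^+(Q_{k'}-Q_k)(A_k^-)^*=P_{k'}^+P_k^--P_{k'}^-P_k^+=P_{k'}^+-P_k^+\,.
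\end{equation}
Consider the jointly continuous functions
$$
\alpha_2(k,l)=\Big\langle g,\big[e_l+G^+(k)(1-V_2G^+(k))^{-1}V_2e_l\big](t)\Big\rangle\,,
$$
and $\alpha_1(k,l)$, defined in the same way with $f$, $G^-$ and $V_1$. By \eqref{A}, $\Omega_2(A_k^+)^{-1}=(1-G^+V_2)^{-1}E$. Hence, for $\hat h\in C_c^\infty$,
$$
\ip g{\Omega_2(t)(A_k^+)^{-1}h}=\frac1{2\pi}\int\alpha_2(k,l)\,\hat h(l)\,dl\,,
$$
and similarly for $\alpha_1$. Eq.~\eqref{QQ} now yields
\begin{equation}\label{GG}
\Gamma(k')-\Gamma(k)=-\frac1{2\pi}\int_k^{k'}\alpha_2(k',l)\,\overline{\alpha_1(k,l)}\,dl\,.
\end{equation}
Since $\alpha_2(k,k)\overline{\alpha_1(k,k)}=\Phi(k+i0)$, the first claim follows. The second holds because $Q_k$ tends strongly to $0$ at $+\infty$ and to $1$ at $-\infty$.

Let $\delta>0$ be the distance between the supports. Since $m_j(\cdot\,,t,k)\to0$ in $\cH$, and $f$ and $g$ are smooth, $\Phi(k)=o(1)\,e^{-\delta\im k}$ in the upper half-plane. The last claim is then Jordan's lemma.\QED

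\head{Lemma 4} Let $V\in\cV$. Then $\dim W_\ka=N$ at every non-real $\ka$. Let $\Sigma$ be a finite set of non-real points and $\la$ a linear functional on $\bigoplus_{\ka\in\Sigma}\cJ_\ka$, so that $\la(\psi)$ is a combination of Laurent coefficients of $\psi$. Then $\la(\psi)$ vanishes identically in each of the following cases:

(i) $\la(\psi)$ vanishes on a half-line at some time $t_0$;

(ii) $\Sigma=\{\ka\}$, and the norm of $\la(\psi)/e_\ka$ in $L^2([0,1]\times\{t\})$ is $O(t^{-a})$ for all $a$ as $t\to+\infty$.

\pf{Proof} Let $q=\prod_\Sigma(k-\ka)^N$. The map $\la\mapsto u_\la=\la(e_k/q)$ is an isomorphism onto the space of free solutions annihilated by $q(p)^2$. Let $L(z,k)$ be the polynomial in $k$ of degree less than $2\deg q$ which is congruent to $q\mu$ modulo $q^2$. Then
$$
\la(\psi)=L(z,p)\,u_\la\,,
$$
with the coefficients of $L$ written on the left. Take $z_\nu=(\pm\nu,t_0)$, going to infinity along the half-line, in case (i), and $z_\nu=(0,\nu)$ in case (ii). The coefficients of $L-q$ are combinations of Laurent coefficients of $m$. Their translates by $z_\nu$ therefore tend to zero in $L^2([0,1]\times\{0\})$; in case (ii) this follows from Lemma~1(b).

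Let $\cC$ be the space of all $\la$ satisfying (i) for the given half-line, or (ii), respectively. The functions $x\mapsto u_\la(z_\nu+(x,0))$, $\la\in\cC$, form a subspace of $\ker q(p)^2$ of dimension $\dim\cC$. Along a subsequence, these subspaces converge. Any element $u$ of the limit is the limit of the translates of certain $u_{\la_\nu}$, with $\la_\nu\in\cC$. The translates of $\la_\nu(\psi)$ tend to zero in $L^2(0,1)$. This is obvious in case (i). In case (ii) it holds because $e_\ka(z_\nu)\la_\nu$ grows at most polynomially, $u_\la/e_\ka$ being a polynomial in $z$. Thus $q(p)u=0$, and we conclude that
$$
\dim\cC\le\deg q=N|\Sigma|\,.
$$

The annihilator of $W_\ka$ consists of the $\la$ with $\la(\psi)\equiv0$. Taking $\Sigma=\{\ka\}$, we get $\dim W_\ka\ge N$, and likewise $\dim W_{\bar\ka}\ge N$. By \eqref{bil}, $W_\ka$ is orthogonal to the conjugate of $W_{\bar\ka}$ under the residue pairing, which is non-degenerate on the $2N$-dimensional space $\cJ_\ka$. Hence both dimensions equal $N$. The direct sum of the annihilators of the $W_\ka$, $\ka\in\Sigma$, is therefore a subspace of $\cC$ of dimension $N|\Sigma|$, and so it is all of $\cC$.\QED

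\pf{Proof of Theorem 2} We divide the proof into five steps.

{\em Step 1.} Let the support of $g$ lie strictly to the right of that of $f$. By Lemma~3 and the regularity of $S$,
$$
\ip g{Tf}=\frac1{2\pi}\int_\RR\Phi(k+i0)\,dk=i\sum_{\im\ka>0}\Res_{k=\ka}\Phi\,.
$$
The same argument applies to $T^*$, with $V_1$ and $V_2$ exchanged. Hence, off the diagonal, $T$ has the kernel
\begin{equation}\label{K}
K(x,y,t)=\pm i\sum_{\pm\im\ka>0}\Res_{k=\ka}\psi_2(x,t,k)\,\overline{\psi_1(y,t,\bar k)}\,,\qquad\pm(x-y)>0\,.
\end{equation}
We can write this as $K=\pm\chi_\pm(x,t)\,\vp_\pm(y,t)^\dagger$. Here $\chi_\pm$ and $\vp_\pm$ are finite rows of combinations of Laurent coefficients of $\psi_2$ and $\psi_1$, respectively, and the entries of each row are linearly independent. By Lemma~4 they remain independent on every half-line, at every time. The row $\vp_\pm$ comes from points of the half-plane $\mp\im k>0$, so it is square integrable near $x=\mp\infty$. Put $\chi=(\chi_+,\chi_-)$ and $\vp=(\vp_+,\vp_-)$.

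{\em Step 2.} The operator $T-1$ is compact. The compression of $T-1-K$ to a bounded interval is thus compact, and by Step~1 it commutes with the characteristic functions of all subintervals. It is then a compact multiplication operator, hence zero. Thus $T=1+K$.

{\em Step 3.} Let $H_j=p^2+V_j$. Since $V_j\in L^2$, the vector $\Omega_j(t)^*f$ is absolutely continuous in $t$, with derivative $i\Omega_j(t)^*H_jf$. Therefore $i\pa_t\ip g{Tf}=\ip{H_2g}{Tf}-\ip g{TH_1f}$. In other words, the distribution $\delta(x-y)+K$ is annihilated by
$$
\Lambda=i\pa_t+\pa_x^2-\pa_y^2-V_2(x,t)+V_1(y,t)\,.
$$
The entries of $\chi$ and $\vp$ solve the TDSE for $V_2$ and $V_1$, respectively. Only the jump of $K$ across the diagonal contributes to $\Lambda K$, and $\Lambda K=2\delta(x-y)\,\pa_x(\chi\vp^\dagger)$. To justify this one mollifies $\chi$ and $\vp$; all products converge in $L^1_{\rm loc}$, since $\chi,\vp\in L^6_{\rm loc}$ and $V_j\in L^2$. As $\Lambda\delta(x-y)=(V_1-V_2)\delta(x-y)$, we obtain
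\begin{equation}\label{V21}
V_2-V_1=2\pa_x(\chi\vp^\dagger)\,.
\end{equation}

{\em Step 4.} Fix $t$. Let $M_+=\int_{-\infty}^x\vp_+^\dagger\vp_+$ and $M_-=\int_x^\infty\vp_-^\dagger\vp_-$, and let $M_0$ be a primitive of $\vp_+^\dagger\vp_-$. Define
$$
\sigma_+=\vp_++\chi_+M_++\chi_-M_0^\dagger\,,\qquad\sigma_-=\vp_-+\chi_+M_0-\chi_-M_-\,.
$$
The identity $TT^*=1$ reads $K+K^*+KK^*=0$. Its kernel for $x>y$ is
$$
\chi_+(x)\,\sigma_+(y)^\dagger=\sigma_-(x)\,\chi_-(y)^\dagger\,.
$$
By the independence of $\chi_+$ and of $\chi_-$ on half-lines, there is a matrix $c$, independent of $x$, such that $\sigma_-=\chi_+c$ and $\sigma_+=\chi_-c^\dagger$. Replacing $M_0$ by $M_0-c$, we achieve $\sigma_\pm=0$. This means that
$$
\vp=\chi M\,,\qquad M=\begin{pmatrix}-M_+&-M_0\\-M_0^\dagger&M_-\end{pmatrix}\,.
$$
The matrix $M$ is Hermitian and $M_x=-\vp^\dagger\vp$. It is invertible because $M_\pm>0$. Hence $\chi\vp^\dagger=\vp M^{-1}\vp^\dagger=-\pa_x\log|\det M|$, and (a) follows from Step~2 and \eqref{V21}.

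{\em Step 5.} The residue at $\ka$ in \eqref{K} depends only on the truncations of both factors to $\cJ_\ka$. If the spaces $W_\ka$ of $V_1$ and $V_2$ coincide, this residue therefore vanishes by the identity \eqref{bil} for $V_1$. Under the hypothesis of (b) we thus have $K=0$ for $x>y$. Exchanging $V_1$ and $V_2$ gives $K=0$ for $x<y$, and \eqref{V21} yields $V_1=V_2$.\QED

\pf{Remark} If $\vp$ and $\chi$ are smooth, then $M$ also satisfies the second equation in \eqref{Mxt}. Indeed, substituting $\vp=\chi M$ into the TDSE gives $\chi(iM_t-\vp^\dagger\vp_x+\vp_x^\dagger\vp)=0$. The bracket does not depend on $x$, and the entries of $\chi$ are independent by Lemma~4 (those of $\chi_+$ and $\chi_-$ come from different points). Thus $V_2$ is obtained from $\psi_1$ by quadratures and a choice of finitely many constants.

\medskip
\pf{Proof of Theorem 3} We first show, without assuming regularity, that $V_1$ and $V_2$ have the same discrete data at every point $\ka$ of the upper half-plane.

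For large real $k$, eqs.~\eqref{S} and \eqref{A} give
$$
E^*(1-V_jG^+(k))^{-1}V_jE=i(S-1)(A_k^+)^{-1}\,.
$$
In momentum space, the left-hand side has the continuous kernel $\int\bar e_l\,(1-V_jG^+(k))^{-1}V_je_{l'}\,dz$. Setting $l'=k$, we see that $\int\bar e_l\,V_j\psi_j(k+i0)\,dz$ does not depend on $j$. Let $\rho_k=V_1\mu_1(k)-V_2\mu_2(k)$, which lies in $L^1\cap L^{6/5}$ with any polynomial weight. Taking $l=k+\xi$ and differentiating in $\xi$, we obtain
\begin{equation}\label{mom}
\int\pa_\xi^a\big[e^{-i\xi y+is(\xi^2+2k\xi)}\big]_{\xi=0}\;\rho_k(y,s)\,dy\,ds=0\,,\qquad a=0,1,\dots
\end{equation}
The left-hand side is meromorphic in the upper half-plane and continuous up to the large real points. Hence \eqref{mom} holds in the whole upper half-plane.

Now let $k$ run over a small circle around $\ka$. We estimate $m_1-m_2=G_k\rho_k$ on $[0,1]\times\{t\}$ as $t\to+\infty$. By Lemma~1(a), the part of $\rho_k$ outside the disc $|z|\le t/2$ contributes less than any power of $1/t$. The remaining part contributes
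$$
-\frac i{2\pi}\int_{-\infty}^0e^{i\xi x-it(\xi^2+2k\xi)}R_t(\xi)\,d\xi\,,
$$
where
$$
R_t(\xi)=\int_{y^2+s^2\le t^2/4}e^{-i\xi y+is(\xi^2+2k\xi)}\rho_k(y,s)\,dy\,ds\,.
$$
By \eqref{mom}, each Taylor coefficient of $R_t$ at zero decays faster than any power of $t$. Moreover, $|R_t^{(a)}(\xi)|\le C_a(1+|\xi|)^ae^{t|\xi|\im k}$, while the exponential multiplying $R_t$ has modulus $e^{-2t|\xi|\im k}$. Taylor's formula shows that the integral is $O(t^{-a-1})$ for every $a$. By Cauchy's formula, the Laurent coefficients of $m_1-m_2$ at $\ka$ decay in the same way.

Suppose that $\la$ annihilates the space $W_\ka$ of $V_1$. Then $\la(\psi_2)=\la(\psi_2-\psi_1)$ satisfies condition (ii) of Lemma~4, and so it vanishes. The two spaces $W_\ka$ have the same dimension, and therefore coincide. If $S$ is regular, Theorem~2(b) completes the proof.

Suppose finally that both potentials decay exponentially. As in Step~5, $\Phi$ has no residues in the upper half-plane. Fix a large $R$. On a thin complex rectangle $O$ around $[-R,R]$, the functions $v_je_l$ and $w_je_l$ are holomorphic in $l$ with values in $L^2$. By \eqref{entire}, $v_2G^+(k)w_2$ extends to a holomorphic family of compact operators on $O$. We have
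$$
(1-V_2G^+)^{-1}V_2e_l=w_2(1-v_2G^+w_2)^{-1}v_2e_l\,.
$$
Hence $\alpha_2(k',l)$ extends to $O\times O$, meromorphically in $k'$ and holomorphically in $l$. Similarly, $\overline{\alpha_1(-R,\bar l)}$ is holomorphic in $O$. Eq.~\eqref{GG} with $k=-R$ then extends $\Gamma$ to a single-valued meromorphic function on $O$.

In the upper half of $O$ we have $\Gamma'=-\Phi/2\pi$, since the boundary values agree near $R$. Thus $2\pi(\Gamma(-R)-\Gamma(R))$ is the integral of $\Phi$ along a path from $-R$ to $R$ in the upper half-plane. In the absence of residues, this path may be replaced by the semicircle. By Lemma~3, $\ip g{Tf}=0$ whenever the support of $g$ lies strictly to the right of that of $f$. By symmetry, the same holds if it lies to the left. Steps 2 and 3 above, which do not use regularity, now apply with $K=0$ and give $V_1=V_2$.\QED

It remains to show that the hypothesis of Theorem~2 holds generically.

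\head{Proposition} The potentials with a regular scattering operator form an open subset of $L^{3/2}$. For every real $V\in C_c^\infty(\RR^2)$ there are real $Y_1,\dots,Y_r\in C_c^\infty(\RR^2)$ such that $V_\la=V+\sum\la_jY_j$ belongs to this set for almost all small $\la\in\RR^r$. In particular, the set is open and dense in $\cV$, and in the class of rapidly decreasing potentials.

\pf{Proof} By \eqref{S}, $S$ is norm continuous in $V$. If $S$ is regular, then $(A_k^+)^{-1}$ is uniformly bounded, because $A_k^+$ is continuous and has invertible limits. This proves openness.

Call $(k,u,u')$ a singular triple of $V\in C_c^\infty$ if $k$ is real, $u=G^+(k)Vu$, $u'=G^-(k)Vu'$ and $\|u\|_6=\|u'\|_6=1$. At times later than the support of $V$, the non-zero functions $u(t)$ and $u'(t)$ have spectrum in $(-\infty,k]$ and $[k,\infty)$, respectively. Hence $\bar u'u$ is a non-zero element of a Hardy space $H^1$ in the variable $x$, and cannot be a constant multiple of a real function. It follows that $Y\mapsto\int Y\bar u'u$ maps the real test functions onto $\CC$.

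Suppose that $V_\nu\to V$ uniformly, with supports in a fixed compact set. Then any sequence of singular triples of the $V_\nu$ has a subsequence converging to a singular triple of $V$. Indeed, $k$ stays bounded, by the continuity of $S$ and the limits of $A_k^+$, and we can apply Lemma~1(c) and the strong continuity of \eqref{Gpm}. We can therefore choose $Y_1,\dots,Y_r$ such that the numbers $\int Y_j\bar u'u$ span $\CC$ over $\RR$, for all singular triples of $V_\la$ and all small $\la$.

Consider $1-G^+(k)V_\la$ on $L^2(K)$, where the compact set $K$ contains all the supports. This is a $C^1$ family of Fredholm operators of index zero. Its kernel consists of the functions $u$, and its cokernel of the functions $V_\la u'$. Near a point $(k,\la)$ where the kernel has dimension $d\ge1$, the set where it has dimension $d$ is the zero set of a $d\times d$ Schur complement. In suitable bases, the $\la_j$-derivative of an entry of this matrix is $-\int Y_j\bar u'u$ at the given point. The set is thus locally contained in a submanifold of $\RR^{1+r}$ of codimension two. Countably many such submanifolds cover all the singular pairs $(k,\la)$, and their projection to $\RR^r$ has measure zero.\QED

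\section{Conclusions}\label{sec.con}

We have given the binary Darboux transformation an intrinsic role in the scattering theory of the TDSE. It produces every transparent potential in $L^{3/2}$, and it connects any two potentials in $\cV$ which share a regular scattering operator. The potentials so obtained are in general not equivalent to stationary ones, in contrast with the first-order case treated in \cite{FGKR}. The freedom disappears for rapidly decreasing potentials, whose discrete data are encoded in $S$.

Some questions are not settled here. If $S$ is not regular, the poles of the Jost solution might accumulate on the real axis, and we have proved uniqueness in that case only under exponential decay. We do not know whether it extends to all rapidly decreasing potentials. Nor have we described which pairs of a scattering operator and discrete data actually arise from a potential in $\cV$, except when $S=1$. Such a description would turn Theorem~2 into a complete inverse scattering transform for generic large solutions of the KP-I equation.

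\end{document}
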